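\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem*{out}{Outline}

\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\trf}{\mathrm{trf}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{Poincar\'e diagonals and the transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

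\begin{abstract}
Let $p$ be a fibration with homotopy finite base and fibers. The trace of
its diagonal is the Becker--Gottlieb transfer. We prove that the transfer
is characterized by naturality, normalization and additivity, which settles
a conjecture of Becker and Schultz. We then show that it is not
functorial, and that the transfer of smooth bundles has no functorial
extension to fibrations. It follows that Poincar\'e embeddings of the
diagonal cannot be chosen in families, even rationally and with simply
connected closed manifolds as fibers.
\end{abstract}
\maketitle

\section{Introduction}

In a bundle of closed smooth manifolds, the diagonals of all the fibers can
be given tubular neighborhoods at once, because the choice involved is
contractible. The self-intersection of the diagonal is then the Euler class
of the vertical tangent bundle. Its fiberwise Poincar\'e dual is the
transfer of Becker and Gottlieb \cite{BG1}. Since Euler classes multiply,
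the transfer of a composite of bundles is the composite of the transfers.

We ask how much of this survives in homotopy theory. Klein \cite{Klein}
found the complete obstruction to Poincar\'e embedding the diagonal of a
single Poincar\'e duality space of dimension at least four. It vanishes in
the simply connected case. He set aside the uniqueness problem, which
governs whether such embeddings can be chosen in families.

The self-intersection of the diagonal makes sense without any embedding.
Call a fibration $p\colon E\to B$ \emph{finite} if its base and fibers are
homotopy finite. Let $E^+$ be the fiberwise suspension spectrum of
$E\amalg B$, and let $\Sph_B=B^+$. The trace of the diagonal of $E^+$ is a
fiberwise stable homotopy class
\[
\tau(p)\in[\Sph_B,E^+]_B\,,
\]
the \emph{refined transfer} \cite{BG2}. Collapsing the base gives the
\emph{transfer} $p^!\colon\Sigma^\infty B_+\to\Sigma^\infty E_+$. There are
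two old questions about it. Is it determined by its formal properties? Is
it functorial, in the sense that
\begin{equation}\label{functorial}
(gf)^!\,\simeq\, f^!\circ g^!
\end{equation}
for finite fibrations $f\colon X\to Y$ and $g\colon Y\to B$? We answer both
questions, and apply the second answer to diagonals.

Fix a spectrum $R$. An \emph{additive class} with coefficients in $R$ is a
rule which gives every finite fibration $E\to B$ an element
\[
t(E)\in[\Sph_B,E^+\wedge R]_B\,,
\]
subject to two axioms. Empty fibers are allowed.
\begin{itemize}
\item \emph{Naturality.} The rule is preserved by base change and by fiber
homotopy equivalences.
\item \emph{Additivity.} If $E=E_1\cup_{E_0}E_2$ is a homotopy pushout of
finite fibrations over $B$, with structure maps $j_i\colon E_i\to E$, then
\[
t(E)=j_{1*}t(E_1)+j_{2*}t(E_2)-j_{0*}t(E_0)\,.
\]
\end{itemize}
The refined transfer is an additive class with coefficients in the sphere
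spectrum, and its value on a point is $1$ (see \cite{BS}, \cite{KW}).

\begin{bigthm}\label{unique}
Every additive class $t$ satisfies $t=\tau\wedge r$, where $r\in\pi_0(R)$ is
the value of $t$ on a point. In particular, the refined transfer is the only
additive class with coefficients in the sphere spectrum whose value on a
point is $1$.
\end{bigthm}

\begin{bigthm}\label{counter}
The transfer is not functorial.
\begin{enumerate}
\item For each $m\ge3$ there is a fibration $g\colon Y\to S^m$, whose fiber
is a simply connected wedge of three spheres, and a principal circle bundle
$f\colon X\to Y$, such that $f^!$ is null but
\[
(gf)^!\colon\Sigma^\infty S^m\to\Sigma^\infty X_+
\]
is the inclusion of a wedge summand. Hence \eqref{functorial} fails in every
nonzero homology theory.
\item For each $m\ge2$ there is a finite fibration $g\colon Y\to S^m$ and a
double cover $f\colon X\to Y$ for which \eqref{functorial} fails in rational
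cohomology.
\end{enumerate}
\end{bigthm}

Theorem \ref{unique} shows that this defect cannot be repaired within the
axioms. It cannot be repaired by giving up additivity either.

\begin{bigthm}\label{nogo}
There is no rule assigning to each finite fibration $p\colon E\to B$ a
homomorphism $t_p\colon H^*(E;\Q)\to H^*(B;\Q)$ such that
\begin{enumerate}
\item $t_p$ is invariant under fiber homotopy equivalence;
\item $t_p$ is induced by $p^!$ when $p$ is a bundle of compact smooth
manifolds;
\item $t_{gf}=t_g\circ t_f$.
\end{enumerate}
\end{bigthm}

A \emph{fiberwise diagonal} for a fibration with Poincar\'e fibers is a
family of Poincar\'e embeddings of the diagonals of the fibers (see \S2).

\begin{bigthm}\label{diagonal}
\begin{enumerate}
\item Let $g$ be a finite fibration whose fibers are simply connected
Poincar\'e spaces. If $g$ has a fiberwise diagonal, then \eqref{functorial}
holds for every finite fibration $f$.
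\item For each $m\ge3$ there are closed simply connected smooth manifolds
$M$, of arbitrarily large dimension, and fibrations $g$ over $S^m$ with fiber
$M$, for which \eqref{functorial} fails rationally with $f$ a principal
circle bundle. No pullback of $g$ along a map $S^m\to S^m$ of nonzero degree
has a fiberwise diagonal.
\end{enumerate}
\end{bigthm}

{\flushleft\it Remarks:}

{\flushleft (1).} Becker and Schultz \cite{BS} characterized the transfer of
smooth bundles by naturality, normalization, additivity and a product
formula. They conjectured that the same axioms suffice for fibrations. Klein
and Williams \cite{KW} proved this for fibrations which reduce to bundles of
compact topological manifolds. Theorem \ref{unique} proves it for all finite
fibrations, and shows that the product formula is redundant.
\medskip

{\flushleft (2).} Formula \eqref{functorial} was the main assertion of Klein
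and Malkiewich \cite{KM}, where its history is discussed. Their corrigendum
withdrew the proof and left the question open. Klein, Malkiewich and Ramzi
\cite{KMR} established the formula on $\pi_0$, and further positive results
are in \cite{CCRY}. By Theorem \ref{counter} it fails on $\pi_m$ for every
$m\ge2$. We do not decide the case of $\pi_1$.
\medskip

{\flushleft (3).} A fiberwise diagonal is a section of a fibration whose
fiber is the space of Poincar\'e embeddings of the diagonal of $M$. In
Theorem \ref{diagonal}(2), the obstruction to a section is therefore an
element of infinite order in $\pi_{m-1}$ of that space. A different failure
of naturality, for three point configuration spaces of an $S^3$-bundle, was
recently found by Idrissi \cite{Idrissi}.
\medskip

{\flushleft (4).} For a single space, the relation between diagonal
embeddings and the Reidemeister trace is due to Klein and Naef \cite{KN} and
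to Naef and Safronov \cite{NS}. Theorem \ref{diagonal}(1) is the family
version of their argument, combined with the free loop space approach to
\eqref{functorial} found in \cite{LM} and \cite{CCRY}.
\medskip

The proof of Theorem \ref{unique} borrows an idea from stable $K$-theory
\cite{Waldhausen}, \cite{DM}: an additive invariant, evaluated on
automorphisms of the form $1+\phi$, behaves like a trace of $\phi$. We use
this to convert an additive class into an endomorphism of $E^+$. To identify
the endomorphism we pull $E$ back over itself and evaluate on the diagonal
section.

Theorem \ref{counter} uses clutching functions of a similar kind, written as
Whitehead products. Such functions are familiar from pseudoisotopy theory.
In a circle bundle each cell of the base is covered by two cells, of
adjacent dimensions, and one expects their contributions to a trace to
cancel. The Jacobi identity allows us to arrange that exactly one of the two
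contributes.

\begin{out}
In \S2 we fix conventions and record two ways of computing transfers. In \S3
we extract a trace from an additive class, and \S4 contains the proof of
Theorem \ref{unique}. The fibrations used in our examples are constructed in
\S5. Theorems \ref{counter}, \ref{nogo} and \ref{diagonal} are proved in
\S6, \S7 and \S8. The last four sections are independent of \S3 and \S4.
\end{out}

\section{Preliminaries}

\subsection*{Spaces and spectra}
We work in the $\infty$-categories of spaces and spectra, so all limits and
colimits are homotopy invariant. The total space of a finite fibration is
homotopy finite, and a composite of finite fibrations is finite. Homology
and cohomology have integer coefficients unless others are indicated.

Let $\Sp_B$ be the category of spectra parametrized by $B$, that is, of
functors from $B$ to spectra. We write $[P,Q]_B$ for its homotopy classes and
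$\wedge$ for the fiberwise smash product. A map $v\colon W\to W'$ gives a
restriction functor $v^*$, with left adjoint $v_!$ and right adjoint $v_*$.
Thus $E^+=p_!\Sph_E$ for a fibration $p\colon E\to B$. A fibration equipped
with a section is called \emph{sectioned}, and we use the same letter for it
and for its fiberwise suspension spectrum. If $P\in\Sp_B$ has finite fibers,
it has a dual $DP$, again with finite fibers.

\subsection*{The transfer}
The refined transfer of a finite fibration $p\colon E\to B$ is the composite
\[
\Sph_B\longrightarrow E^+\wedge DE^+
\xrightarrow{\ \Delta\wedge1\ }E^+\wedge E^+\wedge DE^+
\longrightarrow E^+
\]
of coevaluation, the diagonal and evaluation. Its colimit over $B$ is $p^!$.
We write $\trf_p\colon H^*(E)\to H^*(B)$ for the induced homomorphism. The
next two lemmas are standard.

\begin{lem}\label{circle}
The transfer of a principal circle bundle is null.
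\end{lem}

\begin{proof}
Let $G$ be the circle group. The bundle $E\to B$ determines a symmetric
monoidal functor from genuine $G$-spectra to $\Sp_B$, which carries
$\Sigma^\infty G_+$ with its diagonal to $E^+$ with its diagonal. So the
refined transfer comes from an equivariant stable map $S^0\to G_+$. By the
Wirthm\"uller isomorphism \cite[II.6]{LMS}, the group of such maps is
$\pi_0(\Sigma\Sph)=0$.
\end{proof}

\begin{lem}\label{matrix}
Let $p\colon E\to B$ be a finite fibration whose fibers have torsion free
homology. Suppose that homogeneous classes $b_1,\dots,b_n\in H^*(E)$ restrict
to a basis of the cohomology of each fiber. Given a homogeneous class
$\omega\in H^*(E)$, write
\[
\omega\, b_i=\sum_j p^*(\lambda_{ij})\,b_j\,,\qquad\lambda_{ij}\in H^*(B)\,.
\]
Then $\trf_p(\omega)=\sum_i\pm\lambda_{ii}$.
\end{lem}

\begin{proof}
Let $H$ be the integral Eilenberg--Mac\,Lane spectrum. Smashing with $H$ is a
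symmetric monoidal functor to parametrized $H$-modules. Hence
$\trf_p(\omega)$ is the trace of the self map of $H\wedge E^+$, of degree
$|\omega|$, given by $(\omega\wedge1)\circ\Delta$. The classes $b_i$ identify
$H\wedge E^+$ with the sum of the constant modules $\Sigma^{|b_i|}H$, and the
self map then has entries $\pm\lambda_{ij}$. Its trace is the sum of the
traces of the diagonal entries. The trace of a self map of a suspension of
the unit is that map, up to sign.
\end{proof}

In each of our applications at most one $\lambda_{ii}$ is nonzero, so the
signs will not matter.

\subsection*{Fiberwise diagonals}
Let $g\colon Y\to B$ be a finite fibration whose fibers are Poincar\'e spaces
of dimension $d$. A \emph{fiberwise diagonal} consists of a
$(d-1)$-spherical fibration $S(\xi)\to Y$ and a homotopy pushout
\begin{equation}\label{square}
\begin{CD}
S(\xi) @>>> C\\
@VVV @VVV\\
Y @>>\Delta> Y\times_BY
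\end{CD}
\end{equation}
whose restriction over each point of $B$ is a Poincar\'e embedding in the
sense of \cite[\S2]{Klein}. We need only one consequence of the last
condition. If $F$ is a simply connected fiber of $g$, then the collapse
$(F\times F)_+\to F^\xi$ pulls the Thom class back to a Poincar\'e dual of
$\pm\Delta_*[F]$.

\section{Additive classes}

Throughout this section, $t$ is an additive class with coefficients in $R$.

\subsection*{Extension to spectra}
Let $W\to B$ be a finite fibration. Let $\cR(W/B)$ be the category of finite
fibrations $E\to B$ equipped with fiberwise maps
$W\to E\xrightarrow{r}W$ whose composite is the identity. Set
\[
t_W(E)=r_*t(E)-t(W)\in[\Sph_B,W^+\wedge R]_B\,.
\]
This function vanishes on the zero object $W$ and is additive for pushouts.
In particular, suspension in $\cR(W/B)$ changes its sign. So $t_W$ extends to
the Spanier--Whitehead category
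\[
\cC(W/B)=\colim\bigl(\cR(W/B)\xrightarrow{\Sigma}\cR(W/B)
\xrightarrow{\Sigma}\cdots\bigr),
\]
where it is additive for cofiber sequences.

\begin{lem}\label{stable}
The category $\cC(W/B)$ is the full subcategory of $\Sp_W$ consisting of the
objects whose restriction to each fiber $W_b$ is built from finitely many
cells. The functions $t_W$ commute with base change. Moreover,
\[
t_W(\Sph_W)=t(W)\qquad\text{and}\qquad t_{W'}(v_!\cM)=v_*t_W(\cM)
\]
for each map $v\colon W\to W'$ of finite fibrations over $B$.
\end{lem}

\begin{proof}
When $B$ is a point, the first statement holds because the objects of
$\cR(W/B)$ are the finite cell objects among retractive spaces over $W$, and
these are compact. In general $\cR(W/B)$ is the limit over $b\in B$ of the
categories $\cR(W_b/b)$. Since $B$ is homotopy finite, this limit commutes
with the filtered colimit which defines $\cC$.

Compatibility with base change is the naturality axiom. The object $\Sph_W$
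is represented by $W\amalg W$, so $t_W(\Sph_W)=2t(W)-t(W)$. Finally, $v_!$ is
represented by $E\mapsto E\cup_WW'$, and additivity gives
\[
t_{W'}(E\cup_WW')=v_*r_*t(E)+t(W')-v_*t(W)-t(W')=v_*t_W(E)\,.\qedhere
\]
\end{proof}

\subsection*{Linearization}
Fix $l\ge1$ and a sectioned finite fibration $V\to B$. Let $W$ be the
fiberwise reduced suspension of $V$, with section $s\colon B\to W$ and
fiberwise loop space $\Omega W$. For $P\in\cC(B/B)$ we have
\[
s^*s_!P\simeq(\Omega W)^+\wedge P\simeq P\oplus(\Omega W\wedge P)\,.
\]
The canonical map $V\to\Omega W$ therefore induces a homomorphism
\[
[\Sigma^lP,V\wedge P]_B\longrightarrow[\Sigma^lP,s^*s_!P]_B
=\pi_l\End(s_!P)\cong\pi_l\Aut(s_!P)\,.
\]
The last isomorphism is translation by the identity. We denote the image of
$\phi$ by $1+\phi$.

Use $1+\phi$ as a clutching function. The result is a family of objects of
$\cC(W/B)$ parametrized by $S^{l+1}$, which by Lemma \ref{stable} is an
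object
\[
\cM_\phi\in\cC(W\times S^{l+1}/B\times S^{l+1})\,.
\]
The value of $t$ on $\cM_\phi$ lies in
\[
[\Sph_B,W^+\wedge R]_B\ \oplus\ [\Sigma^{l+1}\Sph_B,W^+\wedge R]_B\,.
\]
Take its second component, apply the projection $W^+\to\Sigma V$, and
desuspend. This defines
\[
T_V(P,\phi)\in[\Sigma^l\Sph_B,V\wedge R]_B\,.
\]
Note that the second component vanishes for a constant family.

\begin{prop}\label{trace}
\begin{enumerate}
\item $T_V(P,\phi)$ is preserved by base change and by equivalences of $P$,
and it is natural for maps $V\to V'$ of sectioned finite fibrations.
\item $T_V(P,\phi)$ is additive in $\phi$.
\item If $P=P_1\oplus P_2$ and $\phi$ has entries $\phi_{ij}$, then
\[
T_V(P,\phi)=T_V(P_1,\phi_{11})+T_V(P_2,\phi_{22})\,.
\]
\item Given $a\colon Q\to P$ in $\cC(B/B)$ and
$\psi\colon\Sigma^lP\to V\wedge Q$, we have
\[
T_V(P,(1\wedge a)\circ\psi)=T_V(Q,\psi\circ\Sigma^la)\,.
\]
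\end{enumerate}
\end{prop}

\begin{proof}
(1) A map $v\colon V\to V'$ gives a functor $(\Sigma v)_!$ which carries
$s_!P$ to $s'_!P$ and $1+\phi$ to $1+(v\wedge1)\phi$. So all three assertions
follow from Lemma \ref{stable}.

(2) The construction applies to any based map from a finite complex $K$ to
$B\Aut(s_!P)$. It produces a class in a reduced cohomology theory of $K$,
naturally in $K$. A class on $S^{l+1}\vee S^{l+1}$ is determined by its two
restrictions. Pulling back along the pinch map gives (2).

(3) By (2) we may assume that $\phi$ has only one nonzero entry. If that entry
is $\phi_{ii}$, then $\cM_\phi$ is the sum of $\cM_{\phi_{ii}}$ and a constant
family. Suppose instead that it maps $P_j$ to $P_i$, with $i\ne j$. Then
$1+\phi$ is a family of automorphisms of the split cofiber sequence
$s_!P_i\to s_!P\to s_!P_j$ which are the identity on both ends. So $\cM_\phi$
is an extension of two constant families, and $T_V(P,\phi)=0$.

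(4) Omit $\Sigma^l$ and $V$ from the notation. On $P\oplus Q$ we have
\[
\begin{pmatrix}1&a\\0&1\end{pmatrix}
\begin{pmatrix}0&0\\ \psi&0\end{pmatrix}
\begin{pmatrix}1&a\\0&1\end{pmatrix}^{-1}
=\begin{pmatrix}a\psi&-a\psi a\\ \psi&-\psi a\end{pmatrix}.
\]
By (1) and (3), the value of $T_V$ on the left side is zero. By (2) and (3),
its value on the right side is $T_V(P,a\psi)-T_V(Q,\psi a)$.
\end{proof}

The class $t$ can be recovered from its linearization.

\begin{prop}\label{recover}
Let $p\colon E\to B$ be a finite fibration. Let $u$ be a map of sectioned
fibrations from the $l$-fold fiberwise reduced suspension of $E\amalg B$ to
$V$. Put
\[
\phi=(u\wedge1)\circ\Sigma^l\Delta\colon\ \Sigma^lE^+\to V\wedge E^+.
\]
Then $T_V(E^+,\phi)=\pm\,u_*\Sigma^lt(E)$.
\end{prop}

\begin{proof}
The suspension of $u$ is a based family of fiberwise maps $v_x\colon E\to W$,
$x\in S^{l+1}$, whose value at the basepoint is $sp$. Regard it as a single
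map
\[
v\colon E\times S^{l+1}\to W\times S^{l+1}
\]
over $B\times S^{l+1}$. By Lemma \ref{stable}, the value of $t$ on $v_!\Sph$
is the image under $v$ of the pullback of $t(E)$. Its second component,
projected to $\Sigma V$, is the suspension of $u_*\Sigma^lt(E)$. It remains
to identify the family $v_!\Sph$.

At the basepoint this family has the value $(sp)_!\Sph_E=s_!E^+$. Self maps
of $E$ over $W$, with respect to $sp$, correspond to fiberwise maps
$E\to\Omega W\times_BE$. A loop in $\map_B(E,W)$ based at $sp$ is a fiberwise
map $\lambda\colon E\to\Omega W$, and the self map which it induces is
$(\lambda,\id)$. Hence the clutching function of $v_!\Sph$ is adjoint to the
family
\[
(\lambda_y,\id)^+\colon E^+\to(\Omega W)^+\wedge E^+,\qquad y\in S^l,
\]
where $\lambda_y$ is $u(y,-)$ followed by $V\to\Omega W$. In the summand
$E^+$ this family is constant at the identity. In the summand
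$\Omega W\wedge E^+$ it is the image of $\phi$. So the clutching function is
$1+\phi$, up to the sign which comes from the direction of the loop
coordinate.
\end{proof}

\section{Proof of Theorem \ref{unique}}

Replace $t$ by the additive class $t-\tau\wedge r$. Then $t$ vanishes on a
point, and by naturality it vanishes on every identity fibration. We must
show that $t(E)=0$ for each finite fibration $p\colon E\to B$.

Put $P=E^+$ and $U=P\wedge DP$. Coevaluation gives a map
\[
\phi_0\colon P\to P\wedge DP\wedge P=U\wedge P\,.
\]
By duality, every map $P\to C\wedge P$ has the form
$(\chi\wedge1)\circ\phi_0$ for some $\chi\colon U\to C$. The same holds after
any base change. We use two instances of this.

First, let $\chi\colon U\to P$ correspond to the diagonal
$\Delta\colon P\to P\wedge P$.

Second, change the base to the homotopy finite space $E$. The fibration
$E\times_BE\to E$ has the diagonal as a section, and this section induces a
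map
\[
a\colon\Sph_E\to p^*P=p^*p_!\Sph_E\,.
\]
It is the unit of the adjunction between $p_!$ and $p^*$. The map
$1\wedge a\colon p^*P\to p^*P\wedge p^*P$ corresponds to
\[
\chi'=1\wedge Da\colon p^*U\to p^*P\,.
\]

Let $V_1$ be the $l$-fold fiberwise reduced suspension of $E\amalg B$. By
Lemma \ref{stable}, applied over $B$ and over $E$, we may choose $l$ so large
that $\Sigma^lU$ is the suspension spectrum of a sectioned finite fibration
$V_0$, and that $\Sigma^l\chi$ and $\Sigma^l\chi'$ come from maps of sectioned
fibrations $V_0\to V_1$ and $p^*V_0\to p^*V_1$. Fix this $l$, and suppress
$\Sigma^l$ from the notation. Define
\[
z=T_{V_0}(P,\phi_0)\ \in\ [\Sph_B,P\wedge DP\wedge R]_B\cong[P,P\wedge R]_B\,.
\]
Proposition \ref{recover}, with $u$ the identity, and Proposition
\ref{trace}(1) give
\[
t(E)=\pm T_{V_1}(P,\Delta)=\pm\chi_*z\,.
\]
It is therefore enough to prove that $z=0$.

Working over $E$, we have
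\[
(p^*z)\circ a\ =\ \chi'_*p^*z\ =\ T_{p^*V_1}(p^*P,1\wedge a)\ =\
T_{p^*V_1}(\Sph_E,a)\,.
\]
The second equality is \ref{trace}(1). The third is \ref{trace}(4), with
$Q=\Sph_E$ and $\psi$ the identity.

Now $a$ comes from an actual section. So Proposition \ref{recover} applies to
the identity fibration of $E$, with $u$ the suspension of that section. It
shows that $T_{p^*V_1}(\Sph_E,a)$ is, up to sign, the image of the value of
$t$ on an identity fibration. This value is zero. Thus $(p^*z)\circ a=0$.

Finally, $(p^*z)\circ a$ is the image of $z$ under the adjunction isomorphism
\[
[p_!\Sph_E,P\wedge R]_B\cong[\Sph_E,p^*P\wedge R]_E\,.
\]
Hence $z=0$, and Theorem \ref{unique} is proved.\qed

\section{Fibrations over spheres}

\subsection*{The construction}
Let $m\ge2$, let $A$ be a connected based finite complex, and let $N>2m$. Put
\[
F=A\vee S^N,
\]
and let $w\in\pi_N(F)$ be the inclusion of the sphere. Suppose that
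$\theta\in\pi_{N+m-1}(F)$ is killed by the collapse $F\to A$.

Define a map $S^{m-1}\times F\to F$ as follows. On $S^{m-1}\times A$ it is the
projection. On $S^{m-1}\times S^N$ it is the composite
\[
S^{m-1}\times S^N\longrightarrow(S^{m-1}\times S^N)\vee S^{N+m-1}
\xrightarrow{(w\circ\pr,\ \theta)}F,
\]
where the first map pinches off a disk in the top cell at the basepoint. This
is a family of self maps of $F$, each homotopic to the identity. It is
therefore the clutching function of a fibration
\[
g\colon Y\to S^m
\]
with fiber $F$, containing the trivial fibration $S^m\times A$. Let
$s\in\pi_m(Y)$ be the section through the basepoint of $A$.

The total space has a cell structure
\[
Y\simeq\bigl((S^m\times A)\vee S^N\bigr)\cup e^{N+m}.
\]
If $\theta=0$, the last cell is attached by the Whitehead product $[s,w]$. In
general this attaching map is modified on a disk by $\theta$. Orienting the
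disk suitably, we find that the attaching map is $[s,w]-\theta$. Thus
\begin{equation}\label{relation}
[s,w]=\theta\qquad\text{in }\pi_{N+m-1}(Y)\,.
\end{equation}
The projection $S^m\times A\to A$ and the constant map on $S^N$ together kill
both $[s,w]$ and $\theta$. So they extend to a map $r\colon Y\to A$.

\subsection*{Cup products}
Write $u(x)$ for the value of a cohomology class $u$ on the Hurewicz image of
a homotopy class $x$. It is zero unless the degrees agree.

\begin{lem}\label{cup}
Let $x_i,y_i$ be homotopy classes of degree at least two in a space $X$.
Suppose that $\sum_i\pm[x_i,y_i]=0$ in $\pi_{n-1}(X)$. Then there is a class
$z\in H_n(X)$ such that
\[
\langle uv,z\rangle=\sum_i\bigl(\pm u(x_i)v(y_i)\pm u(y_i)v(x_i)\bigr)
\]
for all homogeneous $u,v\in H^*(X)$ of positive degree.
\end{lem}

\begin{proof}
Take a wedge with one sphere for each $x_i$ and one for each $y_i$, and attach
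an $n$-cell by the corresponding sum of Whitehead products. The resulting
complex maps to $X$. Its cup products are those of a connected sum of products
of two spheres. Let $z$ be the image of its top class.
\end{proof}

\section{Proof of Theorem \ref{counter}}

We write $\sigma$ for the generator of $H^m(S^m)$ and for its pullback to any
total space. It takes the value $1$ on the section $s$ and vanishes on the
fiber.

\subsection*{The circle bundle}
Let $m\ge3$ and put $k=m-1$. Take $A=S^2\vee S^k$, and let $c\in\pi_2(A)$ and
$a\in\pi_k(A)$ be the two inclusions. Set
\[
a'=[c,a],\qquad w'=[c,w],\qquad\theta=[a,w']\,.
\]
These classes have degrees $m$, $N+1$ and $N+m-1$. Let $g\colon Y\to S^m$ be
the fibration of \S5.

Let $\tilde A\to A$ be the principal circle bundle which is the Hopf bundle on
$S^2$ and is trivial on $S^k$. Thus
\[
\tilde A=S^3\cup_{S^1}(S^k\times S^1)\,.
\]
Let $f\colon X\to Y$ be its pullback along $r$, and let
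$\tilde r\colon X\to\tilde A$ be the bundle map. The fiber of $gf$ is
\[
\tilde F=\tilde A\cup_{S^1}(S^N\times S^1)\,.
\]
Since the circle bounds a disk in $S^3$, we have
\begin{equation}\label{wedge}
\tilde F\simeq S^3\vee S^k\vee S^{k+1}\vee S^N\vee S^{N+1}.
\end{equation}

The homomorphism $\pi_j(X)\to\pi_j(Y)$ is bijective for $j\ge3$. For $j=2$ it
is injective, with image the kernel of the Chern class. So $s,a,a',w,w'$ and
$[c,w']$ lift uniquely to $X$. We keep the same names for the lifts. A
relation among their Whitehead products holds in $X$ if it holds in $Y$.

\begin{lem}\label{hurewicz}
The Hurewicz images of $a'$ and $w'$ in $\tilde F$ are $\pm[S^k\times S^1]$
and $\pm[S^N\times S^1]$.
\end{lem}

\begin{proof}
Let $j$ be $k$ or $N$, and let $K=S^3\cup_{S^1}(S^j\times S^1)$ be the part of
$\tilde F$ lying over $S^2\vee S^j$. The circle bundle extends over
$S^2\times S^j$, with total space
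\[
S^3\times S^j=K\cup(D^{j+2}\times S^1)\,.
\]
The new cell of dimension $j+2$ is attached by the lift of the Whitehead
product. Its Hurewicz image therefore generates the kernel of
$H_{j+1}(K)\to H_{j+1}(S^3\times S^j)$. The class $[S^j\times S^1]$ lies in
this kernel, and it is part of a basis of the free abelian group
$H_{j+1}(K)$. So the two classes agree up to sign.
\end{proof}

Let $q\colon X\to S^m$ be the composite of $\tilde r$ with the collapse
$\tilde A\to S^k\wedge S^1=S^m$. Let $\omega\in H^m(X)$ be the pullback of a
generator along $q$. The map $\tilde r$ is constant on the section. Together
with Lemma \ref{hurewicz}, this gives
\[
\omega(s)=0,\qquad\omega(a')=\pm1\,.
\]

\begin{prop}\label{main}
$\trf_{gf}(\omega)=\pm\sigma$.
\end{prop}

\begin{proof}
We first check the hypothesis of Lemma \ref{matrix}. A basis of
$H^*(\tilde F)$ consists of a homogeneous basis of $H^*(\tilde A)$, in degrees
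at most $m$, and classes $b$ and $b'$ in degrees $N$ and $N+1$. By Lemma
\ref{hurewicz} we may assume that $b(w)=b'(w')=1$.

The classes from $\tilde A$ extend to $X$ by means of $\tilde r$. The
differential in the Wang sequence lowers degrees by $m-1$. Since $m\ge3$ and
$N>2m$, it sends $b$ and $b'$ to degrees strictly between $m$ and $N$, where
the cohomology of $\tilde F$ vanishes. So $b$ and $b'$ extend as well.

The image of $\tilde r^*$ is a subring containing $\omega$, and multiplication
by $\omega$ raises degrees. The diagonal entries belonging to the basis of
$H^*(\tilde A)$ are therefore zero. For reasons of degree,
\[
\omega b=\lambda\,\sigma b,\qquad\omega b'=\lambda'\,\sigma b'
\]
for some integers $\lambda$ and $\lambda'$. By Lemma \ref{matrix} it suffices
to show that $\lambda=0$ and $\lambda'=\pm1$.

Relation \eqref{relation} reads
\[
[s,w]-[a,w']=0\,.
\]
Let $z$ be the class provided by Lemma \ref{cup}. The entries of the second
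bracket have degrees $m-1$ and $N+1$, so this bracket does not contribute to a
product of classes of degrees $m$ and $N$. Hence
\[
\langle\sigma b,z\rangle=\pm\sigma(s)=\pm1,\qquad
\langle\omega b,z\rangle=\pm\omega(s)=0\,.
\]
Thus $\lambda=0$.

Next, $[s,c]=0$ in $Y$, because $Y$ contains $S^m\times A$. Two applications
of the Jacobi identity in $\pi_*(Y)$ give
\[
[s,w']=\pm[c,[s,w]]=\pm[c,[a,w']]=\pm[a',w']\pm[a,[c,w']]\,.
\]
The equality of the two outer expressions holds in $X$. Let $z'$ be the class
which Lemma \ref{cup} associates with it. The entries of the last bracket have
degrees $m-1$ and $N+2$, so it does not contribute to a product of classes of
degrees $m$ and $N+1$. Hence
\begin{align*}
\langle\sigma b',z'\rangle&=\pm\sigma(s)\pm\sigma(a')=\pm1,\\
\langle\omega b',z'\rangle&=\pm\omega(s)\pm\omega(a')=\pm1\,.
\end{align*}
Thus $\lambda'=\pm1$.
\end{proof}

By Proposition \ref{main}, the composite
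\[
\Sigma^\infty S^m\longrightarrow\Sigma^\infty S^m_+
\xrightarrow{(gf)^!}\Sigma^\infty X_+\xrightarrow{\ q\ }\Sigma^\infty S^m
\]
has degree $\pm1$, and so it is an equivalence. On the other hand $f^!$ is
null, by Lemma \ref{circle}. This proves part (1).

\subsection*{The double cover}
Now let $m\ge2$ and take $A=S^1\vee S^m$, with inclusions $\gamma\in\pi_1(A)$
and $a\in\pi_m(A)$. Let $g\colon Y\to S^m$ be the fibration of \S5 for
\[
\theta=[a,\gamma\cdot w]\,.
\]
Let $f\colon X\to Y$ be the pullback along $r$ of the connected double cover
of $A$. Let $\alpha\in H^m(Y)$ be the pullback along $r$ of the class dual to
$a$, so that $\alpha(a)=1$ and $\alpha(s)=0$.

As before, the Wang sequence shows that Lemma \ref{matrix} applies to both $g$
and $gf$, and only the basis elements of degree $N$ can contribute to the
trace.

For $g$ there is one such element $b$, and $b(w)=b(\gamma w)=1$. Applying
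Lemma \ref{cup} to $[s,w]=[a,\gamma w]$ gives $\alpha b=\pm\sigma b$. Hence
\[
\trf_g(\alpha)=\pm\sigma\,.
\]

For $gf$ there are two such elements $b_0$ and $b_1$, dual to $w$ and
$\gamma w$. Note that $\gamma^2w$ has the same Hurewicz image in $X$ as $w$.
Since $\gamma$ acts trivially on $s$, we have two relations
\[
[s,w]=[a,\gamma w],\qquad[s,\gamma w]=[\gamma a,\gamma^2w]\,.
\]
The corresponding homology classes $z_0$ and $z_1$ satisfy
\[
\langle\sigma b_i,z_j\rangle=\pm\delta_{ij},\qquad
\langle f^*\alpha\cdot b_i,z_i\rangle=0\,.
\]
So both diagonal entries vanish, and $\trf_{gf}(f^*\alpha)=0$. However,
\[
\trf_g\trf_f(f^*\alpha)=\trf_g(2\alpha)=\pm2\sigma\,.
\]
This proves part (2), and completes the proof of Theorem \ref{counter}.\qed

\section{Proof of Theorem \ref{nogo}}

Let $\mathbf A(F)$ be Waldhausen's $K$-theory spectrum of a space $F$. The
natural map $\Sigma^\infty F_+\to\mathbf A(F)$ has a retraction
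\cite{Waldhausen}. Let $\Wh(F)$ be its cofiber. We use two known results.

\begin{thm}[Dwyer--Weiss--Williams \cite{DWW}]\label{dww}
A finite fibration $E\to B$ determines a homotopy class of sections of the
parametrized spectrum $b\mapsto\Wh(E_b)$, compatibly with base change. If this
class vanishes, then the fibration is fiber homotopy equivalent to a bundle of
compact smooth manifolds.
\end{thm}

\begin{thm}[Goodwillie \cite{Goodwillie}]\label{goodwillie}
For a simply connected space $F$,
\[
\pi_j\mathbf A(F)\otimes\Q\ \cong\ \bigl(K_j(\Z)\otimes\Q\bigr)\ \oplus\
\overline{HC}_{j-1}\bigl(C_*(\Omega F;\Q)\bigr),
\]
where $\overline{HC}$ denotes reduced cyclic homology.
\end{thm}

\begin{prop}\label{smooth}
There is a finite fibration $g\colon Y\to S^4$ and a principal circle bundle
$f\colon X\to Y$ such that $gf$ is fiber homotopy equivalent to a bundle of
compact smooth manifolds, and $\trf_{gf}\otimes\Q$ is nonzero.
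\end{prop}

\begin{proof}
Start with the circle bundle of \S6 for $m=4$. By \eqref{wedge},
\[
\tilde F\simeq S^3\vee S^3\vee S^4\vee S^N\vee S^{N+1}.
\]
So $C_*(\Omega\tilde F;\Q)$ is equivalent to a tensor algebra with zero
differential, on generators of degrees $2,2,3,N-1$ and $N$. The reduced cyclic
homology of such an algebra is spanned by the nonempty cyclic words in the
generators. There is only one word of degree $3$.

Since $K_4(\Z)\otimes\Q=0$ by \cite{Borel}, Theorem \ref{goodwillie} shows
that $\pi_4\mathbf A(\tilde F)\otimes\Q$ has dimension at most one. It
contains $H_4(\tilde F;\Q)\cong\Q$ as a retract. Hence $\pi_4\Wh(\tilde F)$ is
a torsion group.

We also have $\pi_0\Wh(\tilde F)=\tilde K_0(\Z)=0$. The class which Theorem
\ref{dww} associates with $gf$ is therefore trivial at the basepoint of $S^4$,
and so it comes from an element of $\pi_4\Wh(\tilde F)$. Let $e\ge1$ be the
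order of that element, and pull $X$ and $Y$ back along a map $S^4\to S^4$ of
degree $e$. This multiplies the element by $e$, so Theorem \ref{dww} applies
to the pullback of $gf$. By Proposition \ref{main} and naturality, the
transfer of the pullback of $\omega$ is $\pm e\sigma\ne0$.
\end{proof}

Suppose that a rule $t$ as in Theorem \ref{nogo} exists, and take $f$ and $g$
from Proposition \ref{smooth}. Conditions (1) and (2) give
$t_{gf}=\trf_{gf}\otimes\Q\ne0$. Condition (2) and Lemma \ref{circle} give
$t_f=0$. This contradicts condition (3).\qed

\section{Proof of Theorem \ref{diagonal}}

\subsection*{The free loop transfer}
Let $LE$ denote the free loop space of $E$, with inclusion of constant loops
$c\colon E\to LE$ and evaluation $\ev\colon LE\to E$. For a finite fibration
$p\colon E\to B$, the functor $p^*\colon\Sp_B\to\Sp_E$ preserves compact
objects. It therefore induces a map on topological Hochschild homology,
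\[
p^L\colon\Sigma^\infty LB_+\to\Sigma^\infty LE_+\,.
\]
We use the following facts about it (see \cite{LM} and \cite{CCRY}).
\begin{enumerate}
\item[(a)] $(gf)^L\simeq f^L\circ g^L$.
\item[(b)] $p^!\simeq\ev\circ p^L\circ c$.
\item[(c)] The map $p^L\circ c$ is the colimit over $b\in B$ of the composites
\[
\Sph\xrightarrow{\rho(E_b)}\Sigma^\infty(LE_b)_+\longrightarrow
\Sigma^\infty LE_+\,.
\]
Here $\rho(F)$, the \emph{Reidemeister trace}, is the free loop transfer of
the map from $F$ to a point.
\end{enumerate}
Fact (a) is the functoriality of Hochschild homology, (b) is the main
comparison theorem of \cite{LM}, and (c) is compatibility with base change to
the points of $B$.

The Reidemeister trace is the Hochschild class of the compact object $\Sph_F$.
It can be written in terms of the dual of that object, which is the
\emph{dualizing spectrum}
\[
D_F=\pr_{2*}\Delta_!\Sph_F\in\Sp_F\,.
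\]
Let $\epsilon\colon\pr_2^*D_F\to\Delta_!\Sph_F$ be the counit, a map of
spectra over $F\times F$. Then $\rho(F)$ is the composite
\begin{equation}\label{reidemeister}
\Sph\longrightarrow\colim_FD_F\xrightarrow{\ \Delta^*\epsilon\ }
\colim_F\Delta^*\Delta_!\Sph_F=\Sigma^\infty LF_+\,,
\end{equation}
where the first map is coevaluation (cf.\ \cite{KN}, \cite{NS}). This
description is natural for equivalences of $F$, and so it holds in families.
If $F$ is a Poincar\'e space of dimension $d$, then each fiber of $D_F$ is a
sphere of dimension $-d$ \cite{Dualizing}.

\subsection*{Diagonals give constant loops}
Let $g\colon Y\to B$ have simply connected Poincar\'e fibers and a fiberwise
diagonal \eqref{square}. We write $F$ for a variable fiber $Y_b$. Every map
constructed below is natural in $b\in B$.

Let $S^\xi\in\Sp_F$ be the cofiber of $S(\xi)^+\to\Sph_F$. It is invertible,
and it comes with a zero section $\Sph_F\to S^\xi$. Regard \eqref{square} as a
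pushout of spaces over $F\times F$. It identifies the cofiber of
$C^+\to\Sph_{F\times F}$ with $\Delta_!S^\xi$. We obtain a collapse
$\Sph_{F\times F}\to\Delta_!S^\xi$, whose composite with
$\Delta_!\Sph_F\to\Sph_{F\times F}$ is $\Delta_!$ of the zero section.

Smashing with $\pr_2^*S^{-\xi}$ turns the collapse into a map
\[
\kappa\colon\pr_2^*S^{-\xi}\to\Delta_!\Sph_F\,.
\]
By the previous paragraph and adjunction, $\Delta^*\kappa$ factors as
\begin{equation}\label{factor}
S^{-\xi}\longrightarrow\Sph_F\longrightarrow\Delta^*\Delta_!\Sph_F\,,
\end{equation}
where the second map is the unit. The colimit of this unit over $F$ is the
inclusion of constant loops.

\begin{lem}\label{adjoint}
The adjoint $S^{-\xi}\to D_F$ of $\kappa$ is an equivalence.
\end{lem}

\begin{proof}
At a point $y\in F$ the adjoint is a map between spheres of dimension $-d$.
Compose it with the map from $D_F(y)$ to the Spanier--Whitehead dual of $F_+$
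induced by $\Delta_!\Sph_F\to\Sph_{F\times F}$. The result is a stable map
$F_+\to S^d$.

The cohomology class of this map is the restriction to $F\times y$ of the
pullback of the Thom class along the collapse. That pullback is Poincar\'e
dual to $\pm\Delta_*[F]$, and $\pr_2\circ\Delta$ has degree one. Its
restriction therefore generates $H^d(F)$. So the original map of spheres has
degree $\pm1$.
\end{proof}

Lemma \ref{adjoint} identifies $\kappa$ with $\epsilon$. By
\eqref{reidemeister} and \eqref{factor}, the map $\rho(Y_b)$ factors through
the constant loops, naturally in $b$. Fact (c) then gives
$g^L\circ c\simeq c\circ e$ for some stable map $e\colon B_+\to Y_+$. Applying
$\ev$ and using (b), we find that $e\simeq g^!$. Consequently,
\[
(gf)^!\simeq\ev\circ f^L\circ g^L\circ c
\simeq\ev\circ f^L\circ c\circ g^!\simeq f^!\circ g^!
\]
for every finite fibration $f\colon X\to Y$. This proves part (1).

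\subsection*{Closed fibers}
Return to the circle bundle $X\to Y$ of \S6, in which the fiber of
$Y\to S^m$ is $F=S^2\vee S^k\vee S^N$. Choose $n>2N+m$. Let $K$ be the
boundary connected sum of
\[
S^2\times D^{n-2},\qquad S^k\times D^{n-k},\qquad S^N\times D^{n-N}.
\]
It is a compact parallelizable $n$-manifold homotopy equivalent to $F$.

\begin{lem}\label{pair}
There is a fibration of pairs $(Y,\partial Y)\to S^m$ with fiber
$(K,\partial K)$ whose underlying fibration is equivalent to $Y\to S^m$.
\end{lem}

\begin{proof}
Regard the clutching function of $Y$ as a family of self equivalences of $K$,
parametrized by $S^{m-1}$. Since $K$ is parallelizable, this family is covered
by a family of isomorphisms of tangent bundles. By immersion theory it is
homotopic to a family of immersions of $K$ in its interior.

The manifold $K$ has a spine of dimension $N$, and $n>2N+m$. By general
position we may assume that every immersion in the family is injective near
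the spine. After shrinking $K$ into a small neighborhood of the spine, we have
a family of embeddings $e_x$, $x\in S^{m-1}$.

Let $C_x$ be the closure of the complement of $e_x(K)$ in $K$. By isotopy
extension the manifolds $C_x$ form a bundle over $S^{m-1}$. By general
position, $C_x$ and its two boundary components are simply connected. Since
$e_x$ is a homotopy equivalence, excision and duality show that $C_x$ is an
$h$-cobordism. So both maps in
\[
(K,\partial K)\xrightarrow{\ e_x\ }(K,C_x)\longleftarrow(K,\partial K)
\]
are equivalences of pairs. Together they lift the clutching function to the
self equivalences of the pair $(K,\partial K)$.
\end{proof}

Put $Y_0=\partial Y$ and $Y_1=Y\cup_{\partial Y}Y$. Their fibers over $S^m$
are $\partial K$ and $\partial(K\times[0,1])$. These are closed simply
connected manifolds of dimensions $n-1$ and $n$, and each is a connected sum
of three products of two spheres.

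Both $Y_0$ and $Y_1$ map to $Y$. Let $X_i\to Y_i$ be the pullback of the
circle bundle. The transfer of $X_i\to S^m$ sends the pullback of $\omega$ to
$n_i\sigma$, for some integer $n_i$. Since $X_1=X\cup_{X_0}X$, additivity of
the transfer and Proposition \ref{main} give
\[
n_0+n_1=\pm2\,.
\]

Choose $i$ with $n_i\ne0$. The transfer of $X_i\to S^m$ is then rationally
nonzero, while the transfer of $X_i\to Y_i$ is null by Lemma \ref{circle}.
Thus \eqref{functorial} fails rationally for $Y_i\to S^m$. Pulling back along
a map of nonzero degree multiplies $n_i$ by that degree, so the failure
persists. By part (1), none of these pullbacks has a fiberwise diagonal. This
completes the proof of Theorem \ref{diagonal}.\qed

\end{document}
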